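# The 2D Yang–Mills measure and its master field in the Landau gauge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $SU(N)$ Yang–Mills measure on the whole plane as a Euclidean invariant random connection in the minimal Landau gauge. The connection has the regularity of the Gaussian free field, with mean-square bounds uniform in $N$. Its propagator is free at high momentum and vanishes at zero momentum, as predicted by Gribov and Zwanziger. Letting $N\to\infty$, we show that the master field is the holonomy of a connection with values in a von Neumann algebra, of class $C^{-\kappa}$ in operator norm for every $\kappa>0$. This last result also holds on closed orientable surfaces. The main tool is an Uhlenbeck theorem whose constants depend neither on the rank nor on the volume.

## 1 Introduction

Let $G=SU(N)$ with $N\ge2$, and let $\mathfrak g$ be its Lie algebra. The Yang–Mills (YM) measure on $\mathbb R^2$ is formally

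$$\mu_{\rm YM}(dA)\propto\exp\Big(-\frac N2\int \operatorname{Tr}F^*F\Big)\,dA,\qquad F=\partial_1A_2-\partial_2A_1+[A_1,A_2].$$

It is invariant under the gauge transformations $A^g=gAg^{-1}-dg\,g^{-1}$, and it has a rigorous meaning as a law of holonomies [Dri89, GKS89, Lév03].

Much of physics is instead phrased in terms of $A$ itself, in the Landau gauge $\operatorname{div}A=0$ (in the Euclidean setting also called the Coulomb gauge). Gribov [Gri78] observed that this condition has many solutions on one orbit. The usual remedy is the *minimal* Landau gauge, in which $A$ minimises the $L^2$ norm along its orbit. Gribov predicted that restricting the copies makes the propagator of $A$ vanish at zero momentum, instead of diverging like $|p|^{-2}$. Separately, Witten [Wit80] proposed that at $N=\infty$ the theory is described by a single connection, the master field.

**Question 1.** Does $\mu_{\rm YM}$ have a Euclidean invariant representative in the minimal Landau gauge, with the regularity of the free field? Does such a connection survive the limit $N\to\infty$?

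**Prior work.** Representatives in $C^{-\kappa}$ were first built on the torus by Chevyrev [Che19], and were studied further in [CCHS22, CS26]. Chevyrev, Klose and Mohamed [CKM26] obtain one on the unit square by solving for Coulomb gauges on small squares with regularity structures and patching them. Rougher representatives on compact surfaces are constructed in [DN26, CD+26]. All these results concern finite volume and a fixed group, and none gives a global Landau gauge. The authors of [CKM26] point out that the regularity of $L^2$ minimisers is unclear. They also pose the problem of finding a representative of the master field with natural regularity.

The master field is known as a limit of Wilson loops on the plane [AS12, Lév17] and on closed orientable surfaces [DN20, DL25, Dah26]. On the plane it can be written in the axial gauge [GG95, AS12], which is neither Euclidean invariant nor of free field regularity.

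Zwanziger [Zwa13], following [DZ89], showed that positivity of the Faddeev–Popov operator forces the two-dimensional propagator to vanish at zero momentum. This agrees with simulations [Maa07]. His argument presupposes that the gauge-fixed continuum theory exists, and his bound degenerates as $N\to\infty$.

**Summary of contributions.** We answer Question 1 affirmatively.

- **Landau gauge.** We construct the infinite volume field and prove its regularity.
- **Gluon propagator.** We determine its ultraviolet behaviour and prove infrared suppression uniformly in $N$.
- **Master field.** We solve the large-$N$ problem of [CKM26], in operator norm.

**Open problems.** Our Landau gauge is a subsequential limit. We do not prove that its law is unique, or that lattice Landau gauges converge to it. The $N$-uniform regularity in operator norm holds in an auxiliary invariant gauge, and in the Landau gauge we have it only in mean square.

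### 1.1 Main results, strategy, and outline

Write $\|X\|$ for the operator norm, $\operatorname{tr}=N^{-1}\operatorname{Tr}$, $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^*Y$ and $|X|^2=\langle X,X\rangle$. For random matrices, set $\tau=\mathbb E\operatorname{tr}$ and $\|X\|_p=\tau((X^*X)^{p/2})^{1/p}$. Let $V_r(x)=x+[-r,r]^2$.

An *additive function* on a convex set $V$ is a map $B\colon V^2\to\mathfrak g$ with $B(x,y)+B(y,z)=B(x,z)$ for collinear points. One thinks of $B(x,y)$ as an integral along the segment from $x$ to $y$. Following [CCHS22], set

$$|B|_{\beta;V}=\sup_{x\ne y}\frac{\|B(x,y)\|}{|x-y|^\beta}+\sup_P\frac{\|B(\partial P)\|}{|P|^{\beta/2}},$$

where $P$ runs over triangles in $V$ and $|P|$ is the area. We call $B$ a *form* if it is a locally uniform limit of line integrals of smooth 1-forms. Let $\Omega$ be the space of forms on $\mathbb R^2$ with $|B|_{\beta;V}<\infty$ for all $\beta<1$ and all bounded $V$.

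An element of $\Omega$ is determined by a distribution lying in every $C^{-\kappa}_{\rm loc}$. Its holonomy along a polygon is defined by the Young equation $dy=y\,dB$. A random $B\in\Omega$ is a *representative* of $\mu_{\rm YM}$ if its holonomies along polygonal loops with a common base point have the YM law, modulo simultaneous conjugation.

For smooth $A$ one has $|A^k|^2-|A|^2=|dk|^2-2\langle A,k^{-1}dk\rangle$. The right-hand side is affine in $A$, so minimality makes sense for distributions.

**Definition 1.1.** The *fundamental modular region* $\mathcal F$ is the set of $\mathfrak g$-valued distributional 1-forms $A$ such that

$$2\int\langle A,k^{-1}dk\rangle\le\int|dk|^2 \tag{1.1}$$

for every smooth $k\colon\mathbb R^2\to G$ equal to $1$ outside a compact set.

Elements of $\mathcal F$ are divergence free and have a non-negative Faddeev–Popov operator (Lemma 6.1). Below, no constant depends on $N$.

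**Theorem 1.2 (Landau gauge).** *For every $N\ge 2$ there is a representative $A\in\Omega$ of $\mu_{\rm YM}$ on $\mathbb R^2$ with the following properties.*

1. *The law of $A$ is invariant under all Euclidean motions.*
2. *Almost surely $A\in\mathcal F$.*
3. *For every $\beta<1$ and $|x-y|\le1$, $\ \|A(x,y)\|_2\le C_\beta|x-y|^\beta$.*
4. *One has $A=B^g$, where $(B,g)$ has a Euclidean invariant law, $\|g(x)-g(y)\|_2\le C|x-y|$, and, for an absolute exponent $q$,*
$$\mathbb P\big(|B|_{\beta;V_1(0)}>C_\beta\lambda^q\big)\le e^{-N\lambda^2},\qquad\lambda\ge1,\ \beta<1 .$$

The *propagator* of a translation invariant field is the measure $D$ defined by $\sum_\mu\|A_\mu(f)\|_2^2=\int|\hat f|^2\,dD$. The free propagator is $c_N(2\pi|p|)^{-2}dp$, where $c_N=1-N^{-2}$.

**Theorem 1.3 (Gluon propagator).**

1. *Let $A$ be any translation invariant random element of $\mathcal F$. If $S$ is a union of $J$ annuli $\{2^j\le|p|<2^{j+1}\}$, $j\in\mathbb Z$, then*
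$$\int_S|p|^{-2}D(dp)\le\min\{2N^2,\ C\sqrt J\}.$$
*Moreover $D(\{|p|\le r\})=o(r^2)$ as $r\to0$.*
2. *For the field of Theorem 1.2 and real $f\in C_c^\infty$,*
$$\lim_{r\to0}\ r^2\int|p|^2|\hat f(rp)|^2D(dp)=c_N\|f\|_{L^2}^2 .$$
*The quantity under the limit is at least $\frac12\|f\|^2_{L^2}$ for $r\le r_0(f)$, uniformly in $N$.*

In particular, $D$ has no Källén–Lehmann representation $\int(|p|^2+m^2)^{-1}\varrho(dm)\,dp$ with $\varrho\ge0$. Indeed, part 2 forces $\varrho\neq0$, and then $D(\{|p|\le r\})\ge cr^2$ for small $r$. This is the positivity violation of the Gribov–Zwanziger scenario.

**Remark.** Theorem 1.2 is a non-abelian phenomenon. For $U(1)$, a translation invariant representative with second moments would have white noise as its curl. Then $D\ge c|p|^{-2}dp$, which is not locally finite.

Let $\Phi(\gamma)=\lim_N\mathbb E\operatorname{tr}\operatorname{hol}(\gamma)$ be the planar master field. It is the same for $SU(N)$ and $U(N)$.

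**Theorem 1.4 (Master field).** *There is a von Neumann algebra $\mathcal M$ with a faithful normal tracial state $\tau$, and a form $B$ on $\mathbb R^2$ with skew-adjoint values in $\mathcal M$, such that the following hold.*

1. *In operator norm, $\sup_x|B|_{\beta;V_1(x)}<\infty$ for all $\beta<1$. For every polygonal loop, $\tau(\operatorname{hol}(B,\gamma))=\Phi(\gamma)$.*
2. *There is a unitary-valued $g$, Lipschitz for $\|\cdot\|_2$, such that $\operatorname{div}B^g=0$ and the $*$-distribution of $(B,g)$ is Euclidean invariant. The field $A=B^g$ satisfies Theorem 1.2(3), Theorem 1.3(1) and the lower bound in Theorem 1.3(2).*

Part 1 also holds on closed orientable surfaces; see Theorem 7.1.

**Proof outline.** We first choose a gauge directly from the holonomies (Sections 3 and 4). The obstacle to doing this on the whole plane, uniformly in $N$, is topological: loops in $SU(N)$ must be contracted with bounds independent of $N$. In Section 5, an explicit infinite product of exponentials puts the connection in the form $\nabla^\perp\phi+b$, with $\phi$ small and $b$ locally bounded. The renormalised $L^2$ norm is then coercive on $H^1$. We minimise it in large discs and average over Euclidean motions. Section 6 treats the propagator and Section 7 the master field.

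### 1.2 Notation and preliminaries

Throughout, $\beta\in[\frac34,1)$. Constants $C$ may depend on $\beta$, on test functions and on the diameter of the region considered. The exponent $q$ is absolute. Both may change from line to line, and matrix errors $O(\cdot)$ are in operator norm. We set $\nabla^\perp=(-\partial_2,\partial_1)$, $\Lambda_n=2^{-n}\mathbb Z^2$ and $\Lambda=\bigcup_n\Lambda_n$. All choices in our constructions are made measurably.

Let $U_t$ be Brownian motion on $G$ for the metric $N\operatorname{Tr}X^*Y$. Thus $dU=U\,dW-\frac{c_N}2U\,dt$ and $\mathbb EU_t=e^{-c_Nt/2}$. We use two standard properties of the YM holonomies [Dri89, GKS89, Lév17].

- **(Y1)** Modulo gauge, their law is Euclidean invariant.
- **(Y2)** In a planar polygonal graph, lassos around the bounded faces, with tails in a spanning tree, have independent holonomies. A face of area $a$ has the law of $U_a$.

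We also use the sewing lemma [FH20, Lem. 4.2]. Suppose that, in a Banach space, $\|\Xi_{su}-\Xi_{st}-\Xi_{tu}\|\le L|u-s|^\theta$ for $s<t<u$, with $\theta>1$. Then the Riemann sums of $\Xi$ converge to an additive $I$ with $\|I_{st}-\Xi_{st}\|\le C_\theta L|t-s|^\theta$. We call the bounded quantity the *defect* of $\Xi$.

## 2 Additive functions and holonomies

This section sets up a dictionary between connections and holonomies, with constants independent of $N$.

### 2.1 The operator norm metric

Let $d$ be the bi-invariant length metric on $G$ induced by $\|\cdot\|$, and let $d(u)=d(1,u)\ge\|u-1\|$. The two quantities are not uniformly comparable, as the example $u=e^{2\pi i/N}$ shows.

**Lemma 2.1.**

1. *Every $u\in G$ equals $e^X$ with $X\in\mathfrak g$ and $\|X\|\le2\pi$. In particular $d\le2\pi$.*
2. *If $d(u)<\pi$, then $\log u\in\mathfrak g$ and $\|\log u\|=d(u)$.*
3. *If $(u_t)_{t\in[0,1]}$ is a continuous path in $G$ starting at $1$, then $d(u_1)\le2\pi\sup_t\|u_t-1\|$.*

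*Proof.* (1) The principal arguments of the eigenvalues sum to $2\pi k$, say with $k\ge0$. At least $k$ of them are positive, and we subtract $2\pi$ from $k$ of those.

(2) Along a path from $1$ of length $L<\pi$, each unit vector turns by an angle at most $L$. So all arguments stay in $[-L,L]$. Then $\operatorname{Tr}\log$ is continuous along the path with values in $2\pi i\mathbb Z$, and hence vanishes. This gives $\|\log u\|\le d(u)$, and the path $e^{t\log u}$ gives the converse.

(3) If the supremum is at least $1$, use (1). Otherwise $\log u_1\in\mathfrak g$ by the same continuity argument, and $\|\log u_1\|\le\frac\pi2\|u_1-1\|$. ∎

By (3), Hölder constants of continuous maps on convex sets agree for $d$ and $\|\cdot\|$, up to a factor $2\pi$.

### 2.2 Holonomy fields

A *holonomy field* on $V$, or on $V\cap\Lambda$, assigns to each pair of points an element $h(x,y)\in G$, with $h(x,y)h(y,z)=h(x,z)$ for collinear points. It extends multiplicatively to polygons. Gauge transformations act by $h^g(x,y)=g(x)h(x,y)g(y)^{-1}$. Set

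$$[h]_{\beta;V}=\sup_P\frac{d(h(\partial P))}{|P|^{\beta/2}},\qquad|h|_{\beta;V}=[h]_{\beta;V}+\sup_{x\neq y}\frac{d(h(x,y))}{|x-y|^\beta}.$$

The first quantity is gauge invariant. If the second is finite, then $h$ is uniformly continuous, as one sees by moving one endpoint at a time across a thin triangle.

**Lemma 2.2.** *Let $V$ be bounded and convex, and $M=1+|h|_{\beta;V}<\infty$. The Riemann sums of $h-1$ along segments converge to an additive function $B$ with holonomy $h$, and*

$$|B|_{\beta;V}\le CM^2,\qquad\|h(x,y)-1-B(x,y)\|\le CM^2|x-y|^{2\beta}. \tag{2.1}$$

*If $h_n\to h$ uniformly with $|h_n|_{\beta;V}$ bounded, then $B_n\to B$ uniformly.*

*Proof.* Along a segment, the defect of $h_{st}-1$ is $(h_{st}-1)(h_{tu}-1)$. Sewing gives $B$, the second estimate, the bound on $B(x,y)$ and the continuity statement. The second estimate shows that $h$ solves the Young equation. By Lemma 2.1(2), $B$ takes values in $\mathfrak g$.

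For the triangle bound, split $P$ by the altitude onto its longest side. We may thus assume that $P=(x,y,z)$ has a right angle at $y$, with $L=|x-y|\ge w=|y-z|$. Let $y_t$ and $z_t$ parametrise $[x,y]$ and $[x,z]$, and put $\Xi_{st}=h(y_s,y_t)-h(z_s,z_t)$. With $\ell=L|t-s|$,

$$\|\Xi_{st}\|\le CM\min\{\ell^\beta,\ (\ell w)^{\beta/2}+w^\beta\}\le CM(\ell w)^{\beta/2}.$$

The defect of $\Xi$ on $[s,t]$ is therefore at most $CM^2\ell^\beta(\ell w)^{\beta/2}$. Since $3\beta/2>1$, sewing gives $\|B(x,y)-B(x,z)\|\le CM^2(Lw)^{\beta/2}$. The same bound holds for $B(y,z)$, because $w\le L$. ∎

The distribution associated with $B$ is $B_1=\partial_1[B((c,x_2),x)]$, for any constant $c$, and similarly for $B_2$. Integration by parts gives, for $\psi\in C^\infty_c$, $\psi_\varepsilon=\varepsilon^{-2}\psi(\cdot/\varepsilon)$ and $\varepsilon\le1$,

$$\|B*\psi_\varepsilon(x)\|\le C\|\psi\|_{C^1}|B|_{\beta;V}\,\varepsilon^{\beta-1}, \tag{2.2}$$

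where $V$ is a square containing $x-\operatorname{supp}\psi_\varepsilon$.

If $g\in C^\beta$, expanding $h^g_{st}-1$ with (2.1) shows that $h^g$ corresponds to the Young integral

$$B^g(x,y)=\lim\sum\big(g_sB_{st}g_s^*-(g_t-g_s)g_s^*\big). \tag{2.3}$$

Suppose $B$ is a form. Mollifying $B$ and $g$ and using continuity of the Young integral shows that $B^g$ is a form. Its distribution is $gBg^*-dg\,g^*$, in the sense of Young products $C^\beta\times C^{\beta-1}\to C^{\beta-1}$. Locally uniform limits of forms are also forms.

## 3 Dimension-free Uhlenbeck compactness

The main result of this section is deterministic. Like Uhlenbeck's theorem [Uhl82], it bounds a connection, modulo gauge, by a gauge invariant quantity.

**Theorem 3.1.** *Let $h$ be a holonomy field on $\Lambda$ with $[h]_{\beta;V}<\infty$ for all $\beta<1$ and all bounded $V$. There is $g\colon\Lambda\to G$ such that $h^g$ extends continuously to $\mathbb R^2$ and, for all $\beta$, $r$ and $x$,*

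$$|h^g|_{\beta;V_r(x)}\le C_{\beta,r}\big(1+[h]_{\beta;V_{r+2}(x)}\big)^q .$$

We need two lemmas. The first treats one square by induction on scales, an idea due to Chevyrev [Che19].

**Lemma 3.2.** *Let $Q=[0,1]^2$ and $K_\beta=1+[h]_{\beta;Q}$. There is $g\colon Q\cap\Lambda\to G$ with $|h^g|_{\beta;Q}\le C_\beta K_\beta^q$ for all $\beta$.*

*Proof.* We choose $g$ on successive grids and keep writing $h$ for the transformed field. Let $m_n$ be the maximum of $d(h(e))$ over the edges $e$ of $\Lambda_n\cap Q$.

Fix a small absolute $\varepsilon>0$, put $K=K_{3/4}$, and let $n_0$ be minimal with $K2^{-3n_0/8}\le\varepsilon$. On $\Lambda_{n_0}$ take $g(x)=h(0,x)$. Each edge then carries the holonomy of a triangle of area at most $2^{-n_0}$, so $m_{n_0}\le\varepsilon$.

*Refinement.* Suppose $g$ is chosen on $\Lambda_n$, $n\ge n_0$, and $m_n\le\varepsilon$. At the midpoint of each edge $e$, choose $g$ so that both halves have holonomy $\exp(\frac12\log h(e))$. In each square, treat the vertical mid-segment in the same way. This fixes $g$ at the centre.

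Let $b,t,l,r$ be the logarithms on the bottom, top, left and right sides of a square, oriented along the axes. Put $\delta=m_n^2+K_\beta2^{-n\beta}$. We apply the Baker–Campbell–Hausdorff formula around rectangles, using Lemma 2.1(2).

- The whole square gives $t-b=r-l+O(\delta)$.
- Its left half gives the logarithm $l+\frac12(t-b)+O(\delta)=\frac12(l+r)+O(\delta)$ on the vertical mid-segment.
- Its two lower quarters give the logarithm $\frac14(b+t)+O(\delta)$ on both inner horizontal edges.

Hence

$$m_{n+1}\le\tfrac12m_n+C\big(m_n^2+K_\beta2^{-n\beta}\big). \tag{3.1}$$

Take first $\beta=\frac34$. Since $K2^{-3n_0/4}\le\varepsilon^2$ and $2^{-3/4}>\frac12$, induction gives $m_n\le\varepsilon2^{-3(n-n_0)/4}$ if $\varepsilon$ is small. So the construction never stops, and $m_n^2\le CK^42^{-3n/2}$.

Insert this in (3.1) for general $\beta$. For $n\le n_0$ use $m_n\le2\pi$ and $2^{n_0}\le CK^{8/3}$. We obtain $m_n\le C_\beta K_\beta^42^{-n\beta}$ for all $n\geq 0$.

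*General segments.* Let $|x-y|\asymp2^{-n}$, and let $x_k$, $y_k$ be the roundings of $x$, $y$ down to $\Lambda_k$. The step $[x_k,x_{k+1}]$ is a point, an edge or a diagonal of $\Lambda_{k+1}$. The triangle $(x,x_k,x_{k+1})$ has area $O(4^{-k})$. Summing over $k\ge n$ gives $d(h(x,x_n))\le C_\beta K_\beta^42^{-n\beta}$. The same bound holds for $h(y,y_n)$ and $h(x_n,y_n)$. Two further triangles compare the path $(x,x_n,y_n,y)$ with $[x,y]$. ∎

The second lemma contracts loops. Lipschitz homotopies of unitaries are familiar in controlled $K$-theory [OY15], where one enlarges the matrices. Here the size must stay fixed. We write $|\cdot|_\beta$ for Hölder constants in operator norm.

**Lemma 3.3.** *Let $\gamma\colon[0,1]\to G$ satisfy $\gamma(0)=\gamma(1)=1$, and let $L=1+|\gamma|_{3/4}<\infty$. There is $H\colon[0,1]^2\to G$ with $H(1,t)=\gamma(t)$ and $H(0,t)=H(s,0)=H(s,1)=1$, such that $|H|_\beta\le CL^{4/3}(1+|\gamma|_\beta)$ for all $\beta$.*

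*Proof.* Fix a small absolute $\delta>0$ and an even $m\le C_\delta L^{4/3}$ with $Lm^{-3/4}\le\delta$. Put $p_j(t)=\gamma(jt/m)$, so that $\|p_j-p_{j-1}\|\le\delta$. Let $X_j$ be the logarithm of $p_j(1)$ with spectrum in $i(-\pi,\pi]$ for even $j$, and in $i[0,2\pi)$ for odd $j$.

*Consecutive logarithms almost commute.* Write $u=p_{j-1}(1)$ and $v=p_j(1)$. For smooth $f$ on the circle, Fourier expansion gives $f(u)-f(v)=O(\delta)$. Decompose

$$X_{j-1}=f_1(u)+f_2(u),\qquad X_j=f_3(v)+f_4(v).$$

Here $f_1,f_3$ are smooth, while $f_2,f_4$ are bounded and supported in disjoint closed arcs around the two branch cuts. Commutators involving $f_1$ or $f_3$ are $O(\delta)$. Let $\chi$ be smooth, equal to $1$ on the support of $f_2$ and to $0$ on that of $f_4$. Then

$$f_2(u)f_4(v)=f_2(u)\big(\chi(u)-\chi(v)\big)f_4(v)=O(\delta),$$

and likewise in the opposite order. So $[X_{j-1},X_j]=O(\delta)$, and

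$$e^{tX_{j-1}}e^{-tX_j}=e^{t(X_{j-1}-X_j)}+O(\delta),\qquad t\in[0,1].$$

At $t=1$ the left side is $1+O(\delta)$, and $\|X_{j-1}-X_j\|\le3\pi$. Rounding eigenvalues gives mutually orthogonal projections $P_j,Q_j$ with $X_{j-1}-X_j=2\pi i(P_j-Q_j)+O(\delta)$.

*Factorisation.* The loops $\lambda_j(t)=p_j(t)e^{-tX_j}$ satisfy $\lambda_0=1$ and $\lambda_m=\gamma$. By the above, $\lambda_{j-1}^{-1}\lambda_j$ is within $O(\delta)$ of $e^{2\pi it(P_j-Q_j)}$. Hence

$$\gamma(t)=\prod_{j=1}^me^{\eta_j(t)}e^{2\pi itP_j}e^{-2\pi itQ_j}.$$

Here $\eta_j=O(\delta)$ is skew-Hermitian, vanishes at $0$ and $1$, and satisfies $|\eta_j|_\beta\le C(1+|\gamma|_\beta)$. Since $\det\gamma=1$, continuity gives

$$\sum_j\operatorname{Tr}\eta_j(t)+2\pi it\sum_j(\operatorname{rk}P_j-\operatorname{rk}Q_j)=0\quad\text{for all }t.$$

Taking $t=1$ shows that the second sum vanishes, and then so does the first.

*Contraction.* Let $P_1',P_2',\dots$ be the coordinate projections onto consecutive intervals of $\mathbb Z/N\mathbb Z$, starting at $0$, of lengths $\operatorname{rk}P_1,\operatorname{rk}P_2,\dots$. Define $Q_j'$ in the same way. The total ranks agree, so $\sum P'_j=\sum Q_j'$. Choose skew-Hermitian $Y_j,Z_j$ of norm at most $\pi$ with $P_j=e^{Y_j}P_j'e^{-Y_j}$ and $Q_j=e^{Z_j}Q'_je^{-Z_j}$. Set

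$$H(s,t)=\prod_{j=1}^me^{s\eta_j(t)}\,e^{sY_j}e^{2\pi itP_j'}e^{-sY_j}\,e^{sZ_j}e^{-2\pi itQ'_j}e^{-sZ_j}.$$

This has determinant $1$ and the required boundary values. Hölder constants of unitary factors add, which gives the bound. ∎

*Proof (of Theorem 3.1).* Take $g_\partial=1$ on $\mathbb Z^2$. For each unit edge $[x,x+e]$, write $h(x,x+e)=e^X$ as in Lemma 2.1(1). Define $g_\partial$ on its dyadic points so that $h^{g_\partial}(x,x+te)=e^{tX}$.

Let $Q$ be a unit square of the lattice, and let $g_Q$ be given by Lemma 3.2. On $\partial Q\cap\Lambda$, the function $\gamma=g_\partial g_Q^{-1}$ transforms $h^{g_Q}$ into $h^{g_\partial}$. So along each side,

$$d(\gamma(x),\gamma(y))\le(C_\beta K_\beta^q+2\pi)|x-y|^\beta,$$

and $\gamma$ extends to a Hölder loop. Multiply it by a constant so that it starts at $1$, and apply Lemma 3.3. Place the homotopy on a collar of $\partial Q$ and extend by a constant inside. This yields an extension $\Gamma\colon Q\to G$ of $\gamma$ with $|\Gamma|_\beta\le C_\beta K_\beta^q$.

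The functions $g=\Gamma g_Q$ agree with $g_\partial$ on all edges, so they define $g$ on $\Lambda$. The required bound holds for segments inside each square. A general segment differs by one triangle from a horizontal segment followed by a vertical one, and these split at dyadic points into pieces lying in single squares. Finally, $h^g$ extends by uniform continuity. ∎

## 4 Gauge-fixed Yang–Mills measure

We now verify the hypothesis of Theorem 3.1. Call a random variable $M\geq 0$ *tame* if $\mathbb P(M>C\lambda^q)\le e^{-N\lambda^2}$ for all $\lambda\ge1$. The constant must be independent of $N$ and of the location in the plane. Polynomials in tame variables are tame, and all their moments are bounded uniformly in $N$.

**Proposition 4.1.** *There is a representative $B\in\Omega$ of $\mu_{\rm YM}$ whose holonomy field $h$ has $|h|_{\beta;V_r(x)}$ tame, for all $\beta$ and $r$.*

**Lemma 4.2.** *For all $t>0$ and $\lambda\ge C$, $\ \mathbb P(d(U_t)>\lambda\sqrt t)\le e^{-cN\lambda^2}$.*

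*Proof.* Since $d\le2\pi$, we may assume $t\le1$. Then $U_s-1=M_s+O(t)$ for $s\le t$, where $M_s=\int_0^sU\,dW$. For unit vectors $v,w$, the martingale $\operatorname{Re}(w^*M_sv)$ has quadratic variation at most $s/N$. The unit sphere of $\mathbb C^N$ has a $\frac14$-net with at most $9^{2N}$ points. Hence

$$\mathbb P\Big(\sup_{s\le t}\|M_s\|>2\mu\Big)\le9^{4N}e^{-N\mu^2/2t}.$$

Conclude with Lemma 2.1(3). ∎

*Proof (of Proposition 4.1).* **Triangles.** Restrict the YM holonomies to $\Lambda$. There are at most $C2^{6n}$ triangles with vertices in $\Lambda_n\cap V_{r+1}(x)$. Use (Y2), Lemma 4.2 and a union bound. Outside an event of probability $e^{-N\lambda^2}$, all these triangles, for all $n\ge0$, satisfy

$$d(h(\partial P))\le C\lambda\sqrt{n+1}\,|P|^{1/2}.$$

Let $P$ be any dyadic triangle in $V_r(x)$, with $|P|\asymp2^{-n}$. Round its vertices to $\Lambda_k$ for each $k\ge n$. The first approximation has area $O(2^{-n})$. Passing from $k$ to $k+1$, one vertex at a time, costs six triangles of area $O(2^{-k})$. Therefore

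$$d(h(\partial P))\le C\lambda\sum_{k\ge n}\sqrt{k+1}\,2^{-k/2}\le C_\beta\lambda|P|^{\beta/2}.$$

So $[h]_{\beta;V_r(x)}$ is tame. Theorem 3.1 and Lemma 2.2 now give a continuous field, again called $h$, and an additive function $B$, both with tame norms. Loops with dyadic vertices have the YM law. So do all polygonal loops, because moving vertices slightly changes YM holonomies only by thin triangles.

**$B$ is a form.** Let $\ell=[x,y]$, and let $\ell_n$ be the staircase with $n=k^2$ equal steps along $\ell$. Their difference is the sum of the boundaries of $n$ right triangles $P_i$, based at points $x_i\in\ell$. Set

$$W_i=h(x,x_i)\big(h(\partial P_i)-1\big)h(x,x_i)^{-1}.$$

Group the indices into $k$ blocks of $k$ consecutive ones. By (Y2), $\|W_i\|_2\le C/n$, and the sum of the $W_i$ over a block has $\|\cdot\|_2$ norm at most $C\sqrt k/n$. Within a block, $h(x,x_i)$ varies by at most $Mk^{-\beta}$ with $M$ tame. Using also (2.1),

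$$\mathbb E|B(\ell_n)-B(\ell)|\le C\big(n^{1-2\beta}+k^{-\beta}+k^{-1/2}\big)\to0,$$

uniformly over translates of $\ell$.

For a mollifier $\psi$, put $B_\psi(\ell)=\int\psi(z)B(\ell-z)\,dz$. On axis-parallel segments, $B_\psi$ is by definition the line integral of the smooth form $\psi*B$. By the staircase approximation and continuity, almost surely this holds on all segments. Finally, $B_\psi\to B$ locally uniformly as $\psi$ concentrates. ∎

## 5 Landau gauge

In this section we prove Theorem 1.2.

### 5.1 Removing the gradient part

**Lemma 5.1.** *Let $B$ be as in Proposition 4.1. There are a gauge transformation $u$ and $\mathfrak g$-valued $\phi$, $b$ with*

$$B^u=\nabla^\perp\phi+b,\qquad\|\phi\|\le\tfrac14 .$$

*On each $V_r(x)$, the $C^\beta$ norms of $u$ and $\phi$ and the supremum of $\|b\|$ are tame.*

*Proof.* Below, $M$ denotes tame local constants. Let $\mathsf K$ be a compactly supported truncation of $\frac1{2\pi}\log|x|$, so that $\Delta\mathsf K=\delta_0-\zeta$ with $\zeta\in C_c^\infty$. Decompose $\nabla\mathsf K=\sum_{j\ge0}\mathsf k_j$ smoothly into pieces supported where $|x|\asymp2^{-j}$. Put

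$$\theta_j=\mathsf k^1_j*B_1+\mathsf k^2_j*B_2,\qquad\phi_j=\mathsf k^1_j*B_2-\mathsf k_j^2*B_1 .$$

Then $B=\sum_j(\nabla\theta_j+\nabla^\perp\phi_j)+\zeta*B$. By (2.2),

$$\|\theta_j\|+\|\phi_j\|\le M2^{-j\beta},\qquad\|\nabla\theta_j\|+\|\nabla\phi_j\|\le M2^{j(1-\beta)}.$$

Define $u_n=e^{\theta_0}e^{\theta_1}\cdots e^{\theta_n}$. It converges to some $u$, with

$$\|u-u_n\|\le M2^{-n\beta},\qquad\|\nabla u_n\|\le M2^{n(1-\beta)}.$$

So $u$ has a tame $C^\beta$ norm, and $u_n\to u$ in every $C^\beta_{\rm loc}$.

Let $v_j=e^{\theta_{j+1}}\cdots e^{\theta_n}=1+O(M2^{-j\beta})$. Then

$$u_n^*\nabla u_n=\sum_{j\le n}v_j^*\big(e^{-\theta_j}\nabla e^{\theta_j}\big)v_j=\sum_{j\le n}\Big(\nabla\theta_j+O\big(M2^{j(1-2\beta)}\big)\Big).$$

The errors are summable because $\beta>\frac12$. By continuity of Young products,

$$B^u=u(B-u^*\nabla u)u^*=\sum_ju\,\nabla^\perp\phi_j\,u^*+O(M).$$

With $w_j=u_j\phi_ju_j^*$, we have $u\nabla^\perp\phi_ju^*-\nabla^\perp w_j=O(M2^{j(1-2\beta)})$. Hence $B^u=\nabla^\perp\sum_jw_j+O(M)$.

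It remains to make the potential small. Let $(\chi_z)_{z\in\mathbb Z^2}$ be a smooth partition of unity by translates of a bump function. Let $j_z\geq0$ be minimal such that $\sum_{j\ge j_z}\|w_j\|\le\frac14$ on the support of $\chi_z$. Then $2^{j_z}$ is tame. Set

$$\phi=\sum_z\chi_z\sum_{j\ge j_z}w_j .$$

The difference $\sum_jw_j-\phi$ has a tame gradient, which we absorb into $b$. ∎

From now on, $B$ denotes $B^u$ and $h$ its holonomy field. The conclusions of Proposition 4.1 still hold.

### 5.2 The renormalised energy

For $g\in H^1_{\rm loc}(\mathbb R^2;G)$, set

$$\mathcal J(g)=\operatorname{curl}(g^*\nabla g)=\partial_1g^*\partial_2g-\partial_2g^*\partial_1g .$$

As in Wente's work [Wen69], the point is that this curl is integrable. Integrating $|B^g|^2-|B|^2$ formally by parts leads to

$$\mathcal E_V(g)=\int_V|\nabla g|^2+2\langle\phi,\mathcal J(g)\rangle-2\langle b,g^*\nabla g\rangle .$$

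Since $|\langle\phi,\mathcal J(g)\rangle|\le\|\phi\||\nabla g|^2$, the first two terms form a quadratic form in $\nabla g$ that dominates $\frac12|\nabla g|^2$.

For $g\in H^1_{\rm loc}$ we define the distribution $B^g$ on test 1-forms $f$ by

$$\int\langle B^g,f\rangle=\int-\langle\phi,\operatorname{curl}(g^*fg)\rangle+\langle b-g^*\nabla g,\ g^*fg\rangle. \tag{5.1}$$

If also $g\in C^\beta$, mollifying $g$ shows that this agrees with (2.3).

Let $k$ be smooth, with $k-1$ compactly supported in $V$. Then $(kg)^*\nabla(kg)=g^*\nabla g+g^*(k^*\nabla k)g$, and so

$$\mathcal E_V(kg)-\mathcal E_V(g)=\int|dk|^2-2\int\langle B^g,k^{-1}dk\rangle. \tag{5.2}$$

The next lemma is an adaptation of Morrey's argument [Mor48].

**Lemma 5.2.** *Let $\phi$ be continuous, $b$ locally bounded and $g\in H^1_{\rm loc}$. If $B^g\in\mathcal F$, then $g\in C^\beta_{\rm loc}$ for all $\beta<1$.*

*Proof.* Here $N$ is fixed and constants may depend on it. In two dimensions, smooth $G$-valued maps are dense in $H^1$, by mollification and projection [SU83]. So (5.2) shows that $g$ minimises $\mathcal E$ among all compactly supported $H^1$ perturbations.

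Fix a compact set and $\varepsilon>0$, and consider discs of small radius $r$ centred in that set. If $g'=g$ outside such a disc $V$, then $\int_V(\mathcal J(g')-\mathcal J(g))=0$. We may therefore subtract from $\phi$ its value at the centre. This gives

$$\int_V|\nabla g|^2\le(1+\varepsilon)\int_V|\nabla g'|^2+C_\varepsilon r^2. \tag{5.3}$$

Let $e(r)$ be the Dirichlet energy of $g$ on the disc of radius $r$. It tends to $0$ with $r$, uniformly in the centre. By Fubini, on some circle of radius $r'\in[r/2,r]$ the oscillation of $g$ is at most $Ce(r)^{1/2}$. The harmonic extension $w$ of these boundary values therefore stays close to $G$. For small $r$, its nearest point projection $g'$ satisfies $|\nabla g'|^2\le(1+\varepsilon)|\nabla w|^2$.

By (5.3) and orthogonality, on the disc of radius $r'$,

$$\int|\nabla(g-w)|^2=e(r')-\int|\nabla w|^2\le3\varepsilon\,e(r)+C_\varepsilon r^2 .$$

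Since $|\nabla w|^2$ is subharmonic, it follows for $\vartheta\le\frac12$ that

$$e(\vartheta r)\le(8\vartheta^2+6\varepsilon)e(r)+C_\varepsilon r^2 .$$

Choose $\vartheta$ and $\varepsilon$ with $8\vartheta^2+6\varepsilon\le\vartheta^{1+\beta}$. Iteration gives $e(r)\le Cr^{2\beta}$, and Morrey's lemma concludes. ∎

### 5.3 The infinite volume limit

*Proof (of Theorem 1.2).* **Minimisation.** Let $\mathbb B_L$ be the disc of radius $L$ about the origin. Consider $\mathcal E_{\mathbb B_L}$ on maps in $H^1_{\rm loc}$ equal to $1$ outside $\mathbb B_L$. It is coercive and weakly lower semicontinuous, so it has a minimiser $g_L$. We choose one measurably [BP73]. From $\mathcal E(g_L)\le\mathcal E(1)=0$ we get

$$\mathbb E\int|\nabla g_L|^2\le16\,\mathbb E\int_{\mathbb B_L}|b|^2\le CL^2. \tag{5.4}$$

By (5.2), $B^{g_L}$ satisfies (1.1) for all $k$ supported in $\mathbb B_L$.

**Averaging.** Let $T_Lx=Ox+z$, where $O$ is uniform in $O(2)$ and $z$ is uniform in $\mathbb B_L$, independently of everything else. Pull back $(h,\phi,b,g_L)$ by $T_L$, multiplying $\phi$ by $\det O$. The new fields have the following properties.

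- They satisfy the same tame bounds, and by (Y1) they still represent $\mu_{\rm YM}$.
- By (5.4), $\mathbb E\int_V|\nabla g_L|^2\le C|V|$ for every open $V$.
- Inequality (1.1) holds for $k$ supported in a disc about $0$ whose radius tends to infinity in probability.
- A fixed Euclidean motion changes their law by $o(1)$ in total variation.

For fixed $N$, the triples $(h,\phi,g_L)$ are tight in $C(\mathbb R^4)\times C(\mathbb R^2)\times L^2_{\rm loc}$. We add countably many of the local norms above, and the radius of the disc, as further coordinates. By Skorokhod's theorem, we may assume that along a subsequence everything converges almost surely, with these norms bounded.

Call the limit $(h,\phi,g)$, and let $B$ correspond to $h$. By Lemma 2.2 the forms converge locally uniformly to $B$, so $B\in\Omega$. The fields $b$ converge weakly-$*$ in $L^\infty_{\rm loc}$ to $B-\nabla^\perp\phi$. The maps $g_L$ converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.

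The limit law is Euclidean invariant, and $B$ represents $\mu_{\rm YM}$. The tame bounds and the energy bound persist by lower semicontinuity. Formula (5.1) passes to the limit, so $A=B^g\in\mathcal F$. By Lemma 5.2, $g$ lies in every $C^\beta_{\rm loc}$. Hence $A\in\Omega$, and $A$ is a representative. This proves (1) and (2).

**Mean-square bounds.** By stationarity,

$$\mathbb E|g(x)-g(y)|^2=\mathbb E\int_{[0,1]^2}|g(x+z)-g(y+z)|^2dz\le C|x-y|^2, \tag{5.5}$$

which completes (4). As $g$ is bounded, also $\mathbb E|g(x)-g(y)|^4\le C|x-y|^2$.

By Hölder's inequality and tameness, the defect of $g_sB_{st}g_s^*$ on a segment of length $\ell\le 1$ has $\|\cdot\|_2$ norm at most $C\ell^{\beta+1/2}$. Sewing gives

$$\big\|(gBg^*)(x,y)-g(x)B(x,y)g(x)^*\big\|_2\le C|x-y|^{\beta+1/2}. \tag{5.6}$$

By (5.5) and Fatou's lemma, the remaining term of (2.3) has $\|\cdot\|_2$ norm at most $C|x-y|$. This proves (3). ∎

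## 6 The gluon propagator

We prove the two parts of Theorem 1.3 in turn. Repeated indices are summed.

### 6.1 Infrared bounds

Let $\mathcal W$ be the set of the $N^2$ clock-and-shift unitaries. It contains $1$, and $\sum_{u\in\mathcal W}u^*Xu=0$ for traceless $X$.

**Lemma 6.1.** *Let $A\in\mathcal F$. Then $\operatorname{div}A=0$ and, for all matrix-valued $f\in C_c^\infty$,*

$$\int\operatorname{tr}(f^*A_\mu\partial_\mu f)\le\int|\nabla f|^2. \tag{6.1}$$

*Moreover, $\|A*\psi_R\|\le C_\psi R^{-1}$ for every Schwartz function $\psi$ and every $R>0$.*

*Proof.* Take $k=e^{t\omega}$ in (1.1), so that $k^{-1}dk=t\,d\omega-\frac{t^2}2[\omega,d\omega]+O(t^3)$. The first order gives $\operatorname{div}A=0$. The second gives Faddeev–Popov positivity:

$$\int\langle\omega,[A_\mu,\partial_\mu\omega]\rangle\le\int|\nabla\omega|^2 .$$

This extends to all matrix-valued $\omega$, by splitting $\omega$ into a scalar part, a part in $\mathfrak g$ and a part in $i\mathfrak g$. Take $\omega=fu$ and average over $u\in\mathcal W$. The term in which $A$ multiplies from the right disappears. This is (6.1), whose left side is real because $\operatorname{div}A=0$.

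Next take $f=\chi e^{i\xi\cdot x}vv^*$, with $\chi$ real and $v$ a unit vector. Writing $v^*Av=ia$, we get

$$-\xi\cdot a(\chi^2)\le\|\nabla\chi\|_{L^2}^2+|\xi|^2\|\chi\|_{L^2}^2 .$$

Optimising in $\xi$ and $v$ gives $\|A_\mu(\chi^2)\|\le2\|\chi\|_{L^2}\|\nabla\chi\|_{L^2}$. If $\chi=1$ on the support of $\psi$, then $\psi=(\chi+\psi/4)^2-(\chi-\psi/4)^2$. A partition of unity now bounds $A(\psi)$ for Schwartz $\psi$. Finally, $\mathcal F$ is invariant under translations and under $A\mapsto RA(R\,\cdot)$. ∎

The trial function in the next proof, and the bound for fixed $N$, follow Zwanziger [Zwa13]. The bound that is uniform in $N$ appears to be new.

*Proof (of Theorem 1.3(1)).* By Lemma 6.1, $D$ exists and $D(\{|p|\le r\})\le Cr^2$.

We consider random matrix fields that are jointly stationary with $A$, are bounded by a deterministic constant, and have spectrum in a compact set. For two such fields, define

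$$T(F,F')=\tau(F^*A_\mu\partial_\mu F'),\qquad T(F)=T(F,F).$$

Here $A$ is replaced by a low-pass filtering that retains the sum of the two spectra. By stationarity, the choice of filter is irrelevant. Since $\operatorname{div}A=0$, the form $T$ is Hermitian.

Let $\chi$ be a real Schwartz function with compact spectrum and $\|\chi\|_{L^2}=1$. Apply (6.1) to $L^{-1}\chi(x/L)e^{i\xi\cdot x}F(x)$, take expectations, and let $L\to\infty$. This gives

$$\tau\big(F^*A_\mu(\partial_\mu+i\xi_\mu)F\big)\le\|(\nabla+i\xi)F\|_2^2. \tag{6.2}$$

Fix a direction $\nu\in\{1,2\}$, and take $F=1+\varepsilon\theta$ and $\xi=\varepsilon e_\nu$. The terms of order $\varepsilon$ vanish, because $A$ is traceless and divergence free. At order $\varepsilon^2$,

$$i\tau(A_\nu\theta+\theta^*A_\nu)\le1+\|\nabla\theta\|_2^2-T(\theta). \tag{6.3}$$

Let $w$ be smooth and radial, with $0\le w\le1$ and $w=1$ on $S$, supported in at most $3J$ dyadic annuli. Let $Y$ be the image of $A_\nu$ under the Fourier multiplier $w(p)|p|^{-2}$, and take $\theta=itY$ with $t>0$. Set $I=\int w|p|^{-2}dD_\nu$, where $D_\nu$ is the spectral measure of $A_\nu$. The left side of (6.3) equals $2tI$, and $\|\nabla\theta\|_2^2\le t^2I$.

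Suppose that $-T(\theta)\le\Gamma\|\nabla\theta\|_2^2$. Then $2tI\le1+(1+\Gamma)t^2I$, and the choice $t=(1+\Gamma)^{-1}$ gives $I\le1+\Gamma$. We give two admissible values of $\Gamma$.

First, (6.2) with $\xi=0$ says that $T(F)\le\|\nabla F\|_2^2$. Since $\sum_{u\in\mathcal W}T(u\theta)=0$, we may take $\Gamma=N^2-1$.

Second, let $\theta=\sum_j\theta_j$ be a Littlewood–Paley decomposition. It has $O(J)$ non-zero terms, and

$$T(\theta)=\sum_j\Big(T(\theta_j,\theta_{\le j})+\overline{T(\theta_j,\theta_{<j})}\Big).$$

In the $j$th term, only frequencies $O(2^j)$ of $A$ contribute. By Lemma 6.1, that part of $A$ has operator norm at most $C2^j$. Therefore

$$|T(\theta)|\le C\sum_j2^j\|\theta_j\|_2\|\nabla\theta\|_2\le C\sum_j\|\nabla\theta_j\|_2\|\nabla\theta\|_2\le C\sqrt J\,\|\nabla\theta\|_2^2 .$$

Summing over $\nu$ proves the stated inequality.

It follows that, for each $\delta>0$, at most $C\delta^{-2}$ annuli contribute more than $\delta$ to $\int|p|^{-2}dD$. Since also $D(\{0\})=0$, we get $D(\{|p|\le r\})=o(r^2)$. ∎

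### 6.2 Ultraviolet asymptotics

*Proof (of Theorem 1.3(2)).* We may assume that $f$ is supported in $(0,1)^2$. Let $f_r=f(\cdot/r)$ and $F_r=(\operatorname{curl}A)(f_r)$. Since $\operatorname{div}A=0$, the quantity in the statement equals $r^{-2}\|F_r\|_2^2$.

Write $R_y=[0,y_1]\times[0,y_2]$, so that $f_r=\int\partial_1\partial_2f(y)\mathbf 1_{R_{ry}}dy$. Put

$$Z_r=\int\partial_1\partial_2f(y)\big(h(\partial R_{ry})-1\big)\,dy .$$

For two such rectangles $R,R'$, the loop $\partial R\,(\partial R')^{-1}$ reduces to a simple loop or a figure eight. By (Y2), its holonomy has the law of $U_{|R\triangle R'|}$. Polarisation gives

$$\mathbb E\langle h(\partial R)-1,h(\partial R')-1\rangle=c_N|R\cap R'|+O(r^4).$$

Hence $\|Z_r\|_2^2=c_Nr^2\|f\|_{L^2}^2+O(r^4)$. Also $\|Z_r\|_4\le Cr$, by Lemma 4.2.

Now use (2.1), (5.5) and (5.6) with $\beta=\frac34$. They give

$$F_r=g(0)Z_rg(0)^*+E_r+E'_r,\qquad\|E_r\|_2\le Cr^{5/4},$$

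where the contribution of $-dg\,g^*$ is

$$E_r'=\int\nabla^\perp f_r\cdot\nabla g\,(g-g(0))^* .$$

Let $\omega_r(x)$ be the oscillation of $g$ on $V_r(x)$. By Cauchy–Schwarz and stationarity,

$$\|E_r'\|_2^2\le Cr^2\,\mathbb E\int_{[0,1]^2}|\nabla g|^2\omega_r^2 .$$

For fixed $N$ this is $o(r^2)$, by dominated convergence. This proves the limit.

Uniformly in $N$, we have $\|g(x)-g(0)\|_4\le C|x|^{1/2}$, so Hölder's inequality gives $\|E_r'\|_{4/3}\le Cr^{3/2}$. Pairing $F_r$ with $g(0)Z_rg(0)^*$ yields $\|F_r\|_2\ge\|Z_r\|_2-Cr^{5/4}$. Since $c_N\ge\frac34$, the lower bound follows. ∎

## 7 The master field

We now use the uniformity in $N$ to pass to the limit. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $(\mathcal M,\tau)$ be the tracial ultraproduct of the algebras of bounded random $N\times N$ matrices, with traces $\mathbb E\operatorname{tr}$. Its elements are bounded sequences, modulo those whose $\|\cdot\|_2$ norm tends to $0$ along $\mathcal U$.

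### 7.1 The plane

*Proof (of Theorem 1.4).* Let $h^N,B^N,g^N,A^N$ be the fields of Section 5.3. By tameness, $|h^N|_{\beta;V_r(x)}\le C$ outside an event of probability $e^{-N}$. Discarding such events does not affect classes in $\mathcal M$. So these fields define elements $h(x,y)$, $B(x,y)$ and $g(x)$ of $\mathcal M$.

The algebraic identities, the estimates (2.1) and (5.5), and Euclidean invariance pass to $\mathcal M$. Thus $h$ is the holonomy of $B$, and

$$\tau(h(\gamma))=\lim_{\mathcal U}\mathbb E\operatorname{tr}h^N(\gamma)=\Phi(\gamma).$$

Off the discarded events, the $B^N$ are equicontinuous in norm, so integrals commute with the ultraproduct. In particular, $B_\psi$ is still the line integral of $\psi*B$, and $B$ is a form. This proves (1).

Consider the summand in (2.3), on a segment of length $\ell\le 1$. The defect of its second term is $\pm(g_u-g_t)(g_t-g_s)^*$, whose $\|\cdot\|_1$ norm is at most $C\ell^2$. The defect of the first term was bounded before (5.6). So the sums (2.3) converge in $\|\cdot\|_1$ at a rate independent of $N$, including $N=\infty$. This defines $A=B^g$, and the $\|\cdot\|_2$ bound on the sums gives Theorem 1.2(3).

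By Lemma 6.1, the sequence $(A^N_\mu(f))_N$ is bounded in operator norm for each Schwartz function $f$. By the uniform convergence just noted, its class is $A_\mu(f)$ when $f\in C_c^\infty$. Hence $\operatorname{div}A=0$, and $\int|\hat f|^2dD=\lim_{\mathcal U}\int|\hat f|^2dD^N$. The $N$-independent bounds of Section 6 therefore hold for $D$, and $D(\{|p|\le r\})=o(r^2)$ follows as before. ∎

### 7.2 Closed surfaces

Let $\Sigma$ be a closed connected orientable surface with a smooth area form of total area $\mathsf T$. Tile it by finitely many smoothly embedded copies of $[0,1]^2$, glued along whole edges with matching parametrisations. For example, split each face of a smooth triangulation into three quadrilaterals. Segments and triangles are understood in the coordinates of the tiles.

**Theorem 7.1.** *There is a skew-adjoint $\mathcal M$-valued form $B$ on each tile, agreeing on common edges, with $|B|_\beta<\infty$ in operator norm for all $\beta<1$. For every polygonal loop $\gamma$,*

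$$\tau(\operatorname{hol}(B,\gamma))=\lim_{\mathcal U}\mathbb E\operatorname{tr}\operatorname{hol}(\gamma),$$

*where the expectation is under the $SU(N)$ YM measure on $\Sigma$. Thus $B$ represents the master field of $\Sigma$ whenever the latter exists.*

*Proof.* The proof of Theorem 3.1 works tile by tile. We need the bound of Lemma 4.2 for the holonomy around a triangle of area $a$, and we may assume $a\le\mathsf T/2$.

Let $p_t$ be the heat kernel on $G$. Let $Z_t$ be its convolution with the law of a product of $\operatorname{genus}(\Sigma)$ commutators of independent Haar elements. By [Lév03], the holonomy has density $p_aZ_{\mathsf T-a}/Z_{\mathsf T}(1)$. This is the law at time $a$ of Brownian motion with the drift $\nabla\log Z_{\mathsf T-s}$ at time $s$. It suffices to bound this drift in operator norm.

The group $G$ has non-negative sectional curvature and parallel Ricci tensor. So Hamilton's matrix Harnack inequality [Ham93] applies to the positive solution $Z$ of $\partial_tZ=\frac12\Delta Z$. It gives $\nabla^2\log Z_t\ge-1/t$.

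For orthonormal vectors $v,w$, let $X=i(vv^*-ww^*)$, which has squared length $2N$. The function $\psi(s)=\log Z_t(ue^{sX})$ is $2\pi$-periodic and satisfies $\psi''\ge-2N/t$. Hence $|\psi'|\le4\pi N/t$.

Take $v,w$ to be eigenvectors of $Y=u^{-1}\nabla\log Z_t(u)$. Then $|\psi'(0)|/N$ is the distance between the two eigenvalues. As $Y$ is traceless, $\|Y\|\le4\pi/t$. So the drift is at most $8\pi/\mathsf T$, and the proof of Lemma 4.2 applies with constants depending on $\mathsf T$.

Consequently, the norms on each tile are tame. For fixed $N$, the law of the holonomies in a tile has a bounded density with respect to the planar law with the same area measure. The staircase argument of Section 4 therefore shows that $B^N$ is a form. To approximate up to the boundary of the tile, one dilates slightly before mollifying. We conclude as in the proof of Theorem 1.4(1). ∎

## References

- [AS12] M. Anshelevich, A. Sengupta. Quantum free Yang–Mills on the plane. *J. Geom. Phys.* 62 (2012).
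- [BP73] L. Brown, R. Purves. Measurable selections of extrema. *Ann. Statist.* 1 (1973).
- [CCHS22] A. Chandra, I. Chevyrev, M. Hairer, H. Shen. Langevin dynamic for the 2D Yang–Mills measure. *Publ. Math. IHÉS* 136 (2022).
- [CD+26] R. Chhaibi, N. V. Dang, Y. Guedes Bonthonneau, G. Rivière, T. D. Tô. The Yang–Mills measure on surfaces via Morse theory. arXiv:2607.24640.
- [Che19] I. Chevyrev. Yang–Mills measure on the two-dimensional torus as a random distribution. *Comm. Math. Phys.* 372 (2019).
- [CKM26] I. Chevyrev, T. Klose, A. Mohamed. A PDE approach to the 2D Yang–Mills measure. arXiv:2607.22236.
- [CS26] I. Chevyrev, H. Shen. Invariant measure and universality of the 2D Yang–Mills Langevin dynamic. *Comm. Pure Appl. Math.* 79 (2026).
- [Dah26] A. Dahlqvist. Large N limit of Wilson loops on orientable closed surfaces in the light of Koike–Schur–Weyl duality and spin networks. arXiv:2603.11374.
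- [DL25] A. Dahlqvist, T. Lemoine. Large N limit of the Yang–Mills measure on compact surfaces II. arXiv:2201.05886.
- [DN20] A. Dahlqvist, J. Norris. Yang–Mills measure and the master field on the sphere. *Comm. Math. Phys.* 377 (2020).
- [DN26] N. V. Dang, E. Nohra. The Yang–Mills measure on compact surfaces as a universal scaling limit of lattice gauge models. arXiv:2602.08591.
- [Dri89] B. Driver. YM₂: continuum expectations, lattice convergence, and lassos. *Comm. Math. Phys.* 123 (1989).
- [DZ89] G. Dell'Antonio, D. Zwanziger. Ellipsoidal bound on the Gribov horizon contradicts the perturbative renormalization group. *Nucl. Phys. B* 326 (1989).
- [FH20] P. Friz, M. Hairer. *A Course on Rough Paths*, 2nd ed. Springer, 2020.
- [GG95] R. Gopakumar, D. Gross. Mastering the master field. *Nucl. Phys. B* 451 (1995).
- [GKS89] L. Gross, C. King, A. Sengupta. Two dimensional Yang–Mills theory via stochastic differential equations. *Ann. Physics* 194 (1989).
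- [Gri78] V. Gribov. Quantization of non-Abelian gauge theories. *Nucl. Phys. B* 139 (1978).
- [Ham93] R. Hamilton. A matrix Harnack estimate for the heat equation. *Comm. Anal. Geom.* 1 (1993).
- [Lév03] T. Lévy. Yang–Mills measure on compact surfaces. *Mem. Amer. Math. Soc.* 166 (2003).
- [Lév17] T. Lévy. The master field on the plane. *Astérisque* 388 (2017).
- [Maa07] A. Maas. Two- and three-point Green's functions in two-dimensional Landau-gauge Yang–Mills theory. arXiv:0704.0722.
- [Mor48] C. Morrey. The problem of Plateau on a Riemannian manifold. *Ann. of Math.* 49 (1948).
- [OY15] H. Oyono-Oyono, G. Yu. On quantitative operator K-theory. *Ann. Inst. Fourier* 65 (2015).
- [SU83] R. Schoen, K. Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. *J. Differential Geom.* 18 (1983).
- [Uhl82] K. Uhlenbeck. Connections with $L^p$ bounds on curvature. *Comm. Math. Phys.* 83 (1982).
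- [Wen69] H. Wente. An existence theorem for surfaces of constant mean curvature. *J. Math. Anal. Appl.* 26 (1969).
- [Wit80] E. Witten. The $1/N$ expansion in atomic and particle physics. In *Recent Developments in Gauge Theories*, Plenum, 1980.
- [Zwa13] D. Zwanziger. Some exact properties of the gluon propagator. *Phys. Rev. D* 87 (2013); arXiv:1209.1974.
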